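\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The fine-particle limit for large data]{The fine-particle limit of the $3$D Vlasov--Fokker--Planck--Navier--Stokes system for large data and all times}
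\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in the fine-particle regime of Goudon, Jabin and Vasseur, Leray solutions of the $3$D Vlasov--Fokker--Planck--Navier--Stokes system converge along subsequences to global weak solutions of the inhomogeneous incompressible Navier--Stokes equations. The data may be large and ill prepared, and no regularity of the limit is assumed. The main new estimate says that the particle density stays bounded for all times, up to a remainder whose mass is of the order of the Stokes number. It is proved one trajectory at a time, starting from Galeati's asymmetric Lusin--Lipschitz property of Leray solutions. We then show that the remainder, even if it carries energy, exerts no force in the limit.
\end{abstract}

\maketitle

\section{Introduction}

We study a cloud of small Brownian particles suspended in a viscous fluid on $\T^3=\R^3/\mathbb Z^3$:
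\begin{equation}\label{VNS}\tag{VNS$_\eps$}
\begin{cases}
\partial_t f+v\cdot\nabla_x f=\frac1\eps\nabla_v\cdot\big((v-u)f+\nabla_v f\big),\\[2pt]
\partial_t u+(u\cdot\nabla)u-\Delta u+\nabla p=F:=\frac1\eps\int_{\R^3}(v-u)f\dd v,\qquad \nabla\cdot u=0.
\end{cases}
\end{equation}
Here $f_t(x,v)$ is the distribution of the particles, $u_t(x)$ is the fluid velocity and $\eps>0$ is the Stokes number. We write $\rho=\int f\dd v$ and $j=\int vf\dd v$, and $M$ is the standard Gaussian density on $\R^3$. As $\eps\to0$, friction drives $f$ towards $\rho M(v-u)$. Formally, the mixture becomes a single incompressible fluid of density $1+\rho$:
\begin{equation}\label{INS}\tag{INS}
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \nabla\cdot u=0,\\
\partial_t\big((1+\rho)u\big)+\nabla\cdot\big((1+\rho)u\otimes u\big)-\Delta u+\nabla P=0.
\end{cases}
\end{equation}
This is the \emph{fine-particle regime} of Goudon, Jabin and Vasseur \cite{GJV2}. Both systems have global weak solutions for large data: see \cite{BDGM,CKL} for the kinetic models and \cite[Ch.~2]{Lions} for \eqref{INS}. It is natural to ask whether the weak solutions of the first converge to those of the second, as Golse and Saint-Raymond \cite{GSR} proved for the Navier--Stokes limit of the Boltzmann equation.

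To the best of our knowledge this question has remained open, and the available results stop where smoothness is lost. In \cite{GJV2} the limit is justified by relative entropy, for well-prepared data and as long as \eqref{INS} has a smooth solution. That method was extended to compressible and inhomogeneous carrier fluids in \cite{MV,SuYao}. For the model without Brownian motion, Han-Kwan and Michel \cite{HKM} treated several high-friction regimes by a Lagrangian method. They need a bound on $\nabla u$ in $L^1_tL^\infty_x$, which they obtain for short times or under smallness assumptions. See also \cite{Hofer} for a Stokes fluid, and \cite{GJV1} for the light-particle regime, in which the particles do not act on the limiting fluid.

The first obstruction is that the natural estimates control $\rho$ only in $L^\infty_t(L\log L)_x$ and $u$ only in $L^\infty_tL^2_x\cap L^2_tH^1_x$. These bounds do not exclude concentrations in $\rho u\otimes u$. The limiting density should be bounded, since it is transported by a divergence-free field. Inertial particles, however, do not move incompressibly: they cluster and form caustics where the strain is large \cite{Maxey,FFS}, and the strain of a weak solution is not known to be bounded.

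For fluid trajectories, the lack of a Lipschitz bound was overcome by Galeati \cite{Galeati}. Building on \cite{CarCri,BCDL} and on the estimate of Foias, Guillop\'e and Temam \cite{FGT}, he showed that Leray solutions of the $3$D Navier--Stokes equations have the \emph{asymmetric Lusin--Lipschitz} property
\begin{equation}\label{eq:asym}
|u_t(x)-u_t(y)|\le h_t(x)\,|x-y|\quad\text{for a.e. $t$ and all $x,y$,}
\end{equation}
with $h$ locally integrable. The weight is evaluated along one reference trajectory only, and by incompressibility it is integrable along almost every trajectory. He deduced that almost all trajectories are unique, also in the presence of an arbitrary continuous forcing.

The purpose of this paper is to bring this idea to inertial particles, and to use it to justify the limit from \eqref{VNS} to \eqref{INS} globally in time.

\subsection{Main results and ideas of proof}

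The viscosity, the temperature and the total mass of the particles are set equal to $1$; their values play no role. Define
\[
\cF(u,f):=\frac12\|u\|_{L^2}^2+\iint f\log\frac fM\dd x\dd v,\qquad q:=(v-u)f+\nabla_vf,
\]
so that $F=\eps^{-1}\int q\dd v$.

\begin{definition}\label{def:leray}
A distributional solution $(u,f)$ of \eqref{VNS} on $[0,\infty)$, weakly continuous in time, is a \emph{Leray solution} if:
\begin{itemize}
\item[i)] $u\in L^\infty_\loc L^2\cap L^2_\loc H^1$, each $f_t$ is a probability density, and $\|f_t\|_{L^\infty}+\iint|v|^6f_t$ is locally bounded on $[0,\infty)$;
\item[ii)] for all $t\ge0$,
\begin{equation}\label{eq:free}
\cF(u_t,f_t)+\int_0^t\Big(\|\nabla u_s\|_{L^2}^2+\frac1\eps\iint\frac{|q_s|^2}{f_s}\Big)\dd s\le\cF(u_0,f_0);
\end{equation}
\item[iii)] for a.e. $s$ and all $t\ge s$, $\ \frac12\|u_t\|_{L^2}^2+\int_s^t\|\nabla u\|_{L^2}^2\le\frac12\|u_s\|_{L^2}^2+\int_s^t\langle F,u\rangle$.
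\end{itemize}
\end{definition}

The bounds in i) are not required to be uniform in $\eps$. These are the solutions produced by Leray's approximation scheme, see Remark \ref{rem:existence}. On the data $(u^\eps_0,f_0^\eps)$ we assume that, for some constant $C_0$, some functions $g^\eps$ and some $w^\eps\in C^1(\T^3;\R^3)$,
\begin{gather}
\cF(u_0^\eps,f_0^\eps)\le C_0,\label{H1}\\
f^\eps_0(x,v)\le g^\eps(v-w^\eps(x)),\qquad \|g^\eps\|_{L^1(\R^3)}\le C_0,\qquad \eps\|\nabla w^\eps\|_{L^\infty}\le\tfrac1{10}.\label{H2}
\end{gather}
For instance, one can fix any divergence-free $u_0\in L^2$ and any probability density $f_0\lesssim(1+|v|)^{-10}$. Under \eqref{H1}--\eqref{H2}, $\rho_0^\eps$ is bounded in $L^\infty$ and $u_0^\eps+j_0^\eps$ is bounded in $L^2$.

\begin{theorem}\label{thm:main}
Let $(u^\eps,f^\eps)$ be Leray solutions of \eqref{VNS} with data satisfying \eqref{H1}--\eqref{H2}, such that $\rho^\eps_0\rightharpoonup\rho_0$ and $u_0^\eps+j_0^\eps\rightharpoonup m_0$ as $\eps\to0$. Then, along a subsequence, for every $T<\infty$,
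\[
u^\eps\to u\ \text{ in }L^2([0,T]\times\T^3),\qquad f^\eps\rightharpoonup\rho\,M(v-u)\ \text{ in }L^1([0,T]\times\T^3\times\R^3).
\]
Here $\rho$ is bounded, $u\in L^\infty L^2\cap L^2_\loc H^1$, and $(\rho,u)$ is a global weak solution of \eqref{INS} with initial density $1+\rho_0$ and initial momentum $m_0$.

Suppose moreover that the data are well prepared, in the sense that $m_0=(1+\rho_0)u_0$ with $\nabla\cdot u_0=0$ and $\cF(u_0^\eps,f_0^\eps)\to\frac12\int(1+\rho_0)|u_0|^2+\int\rho_0\log\rho_0$. Then for a.e. $t$
\begin{equation}\label{eq:limitenergy}
\frac12\int(1+\rho_t)|u_t|^2+\int_0^t\|\nabla u_s\|_{L^2}^2\dd s\le\frac12\int(1+\rho_0)|u_0|^2.
\end{equation}
\end{theorem}

As usual, the momentum equation and its initial condition are tested against divergence-free fields. Every bounded probability density $\rho_0$ and divergence-free $u_0\in L^2$ arise from well-prepared data: take $u_0^\eps=u_0$ and $f_0^\eps=\rho_0M(v-w^\eps)$, where $w^\eps\to u_0$ is a sufficiently slow mollification. The particle paths also converge, to the regular Lagrangian flow of $u$ (Proposition \ref{prop:paths}).

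The proof rests on the following estimate, which is uniform in time.

\begin{theorem}\label{thm:density}
There is an absolute constant $C$ such that every Leray solution of \eqref{VNS} with data satisfying \eqref{H1}--\eqref{H2} obeys
\[
\sup_{t\ge0}\int_{\T^3}(\rho^\eps_t-4C_0)_+\dd x\le C\,C_0^2\,\eps .
\]
\end{theorem}

To prove it we freeze the noise, as in \cite{Galeati}. For fixed $\eps$ the field $u^\eps$ satisfies \eqref{eq:asym}. Hence almost every particle trajectory is unique and the flow is classically differentiable there, so that its Jacobian can be computed along that single trajectory. The computation shows that a particle is neither much compressed nor caught in a caustic as long as
\[
\eps\int_0^t\big(\cM|\nabla u^\eps_s|\big)^2(X_s)\dd s
\]
stays small, where $\cM$ is the maximal function. In \cite{Galeati} incompressibility is given and makes the weight integrable. Here each of the two properties implies the other, and a stopping argument closes the loop. We use \eqref{eq:asym} only qualitatively; the uniform bounds come from the energy.

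Theorem \ref{thm:density} falls just short of Theorem \ref{thm:main}. A mass $\eps$ moving at speed $\eps^{-1/2}$ carries an energy of order one, and \eqref{eq:free} allows it to exert a force of order one. We do not exclude such particles. Instead we show that, on time intervals of length $\eps$, they travel in a few straight tubes of width about $\eps$, which slow particles cross very quickly. Testing the fluid equation with a divergence-free field supported near the tubes then shows that their force tends to zero.

This last step uses the Brownian motion, and we do not prove the analogue of Theorem \ref{thm:main} without it. The density bound holds for any noise. It also gives the light-particle limits in $3$D for large data and all times, with or without Brownian motion (Theorem \ref{thm:light}).

\subsection*{Structure of the paper}
Section \ref{sec:flows} develops the pathwise theory of particle trajectories and proves Theorem \ref{thm:density}. Section \ref{sec:fast} deals with fast particles. Section \ref{sec:limits} contains the proof of Theorem \ref{thm:main} and further consequences.

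\subsection*{Notations and conventions}
We abbreviate $L^p([0,T];E)$ to $L^p_TE$ and $L^p_\loc([0,\infty);E)$ to $L^p_\loc E$. Functions on $\T^3$ are identified with periodic functions, and paths are lifted to $\R^3$ when they are subtracted. Matrices carry the operator norm, and $\Pi$ is the Leray projector. The notation $a\lesssim b$ means $a\le Cb$, where $C$ may depend on $C_0$, $T$ and a fixed test function, but never on $\eps$. We often omit the superscript $\eps$.

\section{Inertial particles and near incompressibility}\label{sec:flows}

\subsection{The asymmetric Lusin--Lipschitz property}

We first check that the estimate of \cite{FGT} survives the coupling.

\begin{lemma}\label{lem:FGT}
If $(u,f)$ is a solution satisfying i) and iii) of Definition \ref{def:leray}, then
\begin{equation}\label{eq:class}
u\in L^2_\loc H^1,\qquad \nabla\cdot u=0,\qquad\int_0^T\|u_t\|_{H^2}^{2/3}\dd t<\infty\quad\forall\,T<\infty .
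\end{equation}
\end{lemma}

\begin{proof}
Let $m_6=\int|v|^6f\dd v$. Splitting the velocity integrals at the optimal radius gives $\rho\lesssim\|f\|_{L^\infty}^{2/3}m_6^{1/3}$ and $|j|\lesssim\|f\|_{L^\infty}^{5/9}m_6^{4/9}$. Thus $\rho\in L^\infty_\loc L^3$, $j\in L^\infty_\loc L^{9/4}$ and $F\in L^2_\loc L^2$.

For such a force, local $H^1$ theory, weak--strong uniqueness and iii) give Leray's structure theorem, cf.\ \cite[Ch.~8]{RRS}. That is, $u$ is a strong solution on an open subset of $(0,T)$ of full measure, and $y:=1+\|\nabla u\|_{L^2}^2$ tends to infinity at the right endpoint of each component, unless that endpoint is $T$. On each component, $\dot y+\|\Delta u\|_{L^2}^2\le C(y^3+\|F\|_{L^2}^2)$. Divide by $y^2$, integrate and sum over the components:
\[
\int_0^T\frac{\|\Delta u\|_{L^2}^2}{y^2}\dd t\le1+C\int_0^T\big(y+\|F\|_{L^2}^2\big)\dd t<\infty .
\]
Finally, $\int\|\Delta u\|_{L^2}^{2/3}\le(\int y^{-2}\|\Delta u\|_{L^2}^2)^{1/3}(\int y)^{2/3}$.
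\end{proof}

In the rest of this section $u$ is any field satisfying \eqref{eq:class}. For a.e.\ $t$ we use its continuous representative, which is differentiable a.e.\ because it lies in $W^{1,6}$. The next lemma is the observation of \cite{Galeati}, which rests on \cite[Prop.~9.3]{BCDL}. We include a proof with an explicit weight.

\begin{lemma}\label{lem:asym}
We have $u\in L^1_\loc C^0$, and \eqref{eq:asym} holds for some $h\in L^1_\loc L^1$.
\end{lemma}

\begin{proof}
By H\"older's inequality, $\|u\|_{H^1}^{1/2}\|u\|_{H^2}^{1/2}$ is locally integrable in time. By Agmon's inequality it controls $\|u\|_{C^0}$. Let $B=B_{2|x-y|}(x)$ and $\ell>0$. Use Morrey's potential estimate and split the integral at $|y'-z|=\ell$:
\[
|u_t(x)-u_t(y)|\lesssim\sup_{y'\in B}\int_B\frac{|\nabla u_t(z)|}{|y'-z|^2}\dd z\lesssim\ell^{1/2}\|\nabla u_t\|_{L^6(B)}+\ell^{-1/2}\|\nabla u_t\|_{L^2(B)}.
\]
Optimizing in $\ell$ gives \eqref{eq:asym} with $h_t=C(\cM|\nabla u_t|^2)^{1/4}(\cM|\nabla u_t|^6)^{1/12}$. Since $\cM$ is of weak type $(1,1)$, the two factors lie in $L^{4,\infty}$ and $L^{12,\infty}$. Hence
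\[
\|h_t\|_{L^1}\lesssim\|h_t\|_{L^{3,\infty}}\lesssim\|\nabla u_t\|_{L^2}^{1/2}\|\nabla u_t\|_{L^6}^{1/2}\lesssim\|u_t\|_{H^1}^{1/2}\|u_t\|_{H^2}^{1/2}.\qedhere
\]
\end{proof}

We also need the classical symmetric estimate, cf.\ \cite[Lem.~A.3]{CDL}. With $a_t:=C\cM|\nabla u_t|$ for an absolute constant $C$, for a.e.\ $t$ we have $|\nabla u_t|\le a_t$ a.e.\ and
\begin{equation}\label{eq:sym}
|u_t(x)-u_t(y)|\le(a_t(x)+a_t(y))|x-y|\quad\forall\,x,y,\qquad\|a_t\|_{L^2}\lesssim\|\nabla u_t\|_{L^2}.
\end{equation}

\subsection{A.e.\ uniqueness and differentiability of trajectories}\label{subsec:traj}

Given a continuous path $\gamma$ with $\gamma_0=0$ and a point $z=(x,v)$, consider
\begin{equation}\label{eq:ode}
X_t=x+\int_0^tV_s\dd s,\qquad V_t=v+\frac1\eps\int_0^t\big(u_s(X_s)-V_s\big)\dd s+\gamma_t .
\end{equation}
In the variables $(X,V-\gamma)$ the drift is locally Sobolev, grows at most linearly and has divergence $-3/\eps$. By \cite{DL} there is a regular Lagrangian flow $(X_t,V_t)(z)$. It solves \eqref{eq:ode} for a.e.\ $z$, and it pushes Lebesgue measure forward to a measure of density at most $e^{3t/\eps}$.

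\begin{proposition}\label{prop:regular}
Fix $\gamma$. Almost every $z$ is \emph{regular}, meaning that for every $T<\infty$:
\begin{itemize}
\item[a)] $\int_0^T(h_t+a_t^2)(X_t)\dd t<\infty$. For a.e.\ $t$, $u_t$ is differentiable at $X_t$, with $|\nabla u_t(X_t)|\le a_t(X_t)$ and $\tr\nabla u_t(X_t)=0$.
\item[b)] The solution of \eqref{eq:ode} starting from $z$ is unique.
\item[c)] However solutions from the other initial points are selected, the solution map is differentiable at $z$, and its derivative solves the linearization of \eqref{eq:ode} along $(X,V)$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $u\in L^1_TC^0$, solutions exist from every point, and $V$ is bounded on $[0,T]$ uniformly in $|v|\le L$. The compression bound therefore gives $\int_{|v|\le L}\varphi(X_t(z))\dd z\le C'\|\varphi\|_{L^1}$ for $\varphi\ge0$ and $t\le T$. Here and below in this proof, $C'$ may depend on $\eps$. Part a) follows by Fubini's theorem.

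Let $z$ satisfy a), let $(X',V')$ be any solution starting from $z'$, and set $\zeta=(X'-X,V'-V)$. By \eqref{eq:asym}, $|\dot\zeta_t|\le C'(1+h_t(X_t))|\zeta_t|$. Gr\"onwall's lemma gives $\sup_{[0,T]}|\zeta|\le C'(z)|z'-z|$, which proves b). The remainder
\[
u_t(X'_t)-u_t(X_t)-\nabla u_t(X_t)(X_t'-X_t)
\]
is bounded by $2h_t(X_t)|\zeta_t|$ and is $o(|z'-z|)$ for a.e.\ $t$. By dominated convergence it is $o(|z'-z|)$ in $L^1(0,T)$. Another application of Gr\"onwall's lemma gives c).
\end{proof}

The flow is the limit in measure of the flows of mollified fields, so it depends measurably and in an adapted way on $\gamma$. Let $\kappa\ge0$, let $(X_0,V_0)$ have a bounded density $f_0$, and take $\gamma=\eps^{-1}\sqrt{2\kappa}\,W$ with $W$ an independent Brownian motion. We obtain a strong solution of
\begin{equation}\label{eq:sde}
\mathrm dX_t=V_t\dd t,\qquad\eps\dd V_t=(u_t(X_t)-V_t)\dd t+\sqrt{2\kappa}\dd W_t .
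\end{equation}
Its law has density at most $e^{3t/\eps}\|f_0\|_{L^\infty}$, and by It\^o's formula it solves
\begin{equation}\label{eq:FP}
\partial_tf+v\cdot\nabla_xf=\tfrac1\eps\nabla_v\cdot\big((v-u)f+\tfrac\kappa\eps\nabla_vf\big).
\end{equation}
For a drift as above and a constant diffusion matrix, solutions in $L^\infty_\loc(L^1\cap L^\infty)$ are unique \cite{DL,LBL}. So for a Leray solution of \eqref{VNS}, \emph{$f_t$ is the law of the solution $(X_t,V_t)$ of \eqref{eq:sde} with $\kappa=\eps$}.

\subsection{The density bound}

\begin{lemma}\label{lem:riccati}
Let $y\ge0$ be locally absolutely continuous on $[0,t_*)$, with $\eps\dot y\le-y+\eps y^2+\alpha$. If $\eps y_0\le\frac1{10}$ and $\eps\int_0^{t_*}\alpha^2\le\frac1{25}$, then $\eps y\le\frac14$ on $[0,t_*)$ and $\eps\int_0^{t_*}y^2\le\frac1{10}$.
\end{lemma}

\begin{proof}
As long as $\eps y\le\frac14$, we have $\eps\frac{\mathrm d}{\mathrm dt}y^2\le-\frac32y^2+2\alpha y\le-\frac12y^2+\alpha^2$. Hence
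\[
\eps^2y_t^2+\frac\eps2\int_0^ty^2\le\frac1{100}+\frac1{25}=\frac1{20}<\frac1{16},
\]
so $\eps y$ never reaches $\frac14$.
\end{proof}

The change of variables in the next proof appears in \cite{HKM} for Lipschitz fields. The Riccati equation is familiar from the physics literature \cite{Maxey,FFS}.

\begin{proposition}\label{prop:good}
Let $(X_0,V_0)$ have a density $f_0$ satisfying \eqref{H2}, and let $\gamma$ be any independent continuous process starting at $0$. There is an event $\cG$ such that, for all $t\ge0$ and all Borel sets $A\subset\T^3$,
\[
\PP(\{X_t\in A\}\cap\cG)\le4C_0|A|,\qquad\PP(\cG^c)\le C\,C_0\,\eps\int_0^\infty\|\nabla u_s\|_{L^2}^2\dd s,
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Set $J_t:=\eps\int_0^ta_s(X_s)^2\dd s$, which is finite and continuous for regular initial points. Fix $t$, $\gamma$, and $\xi\in\R^3$ such that $(x,w(x)+\xi)$ is regular for a.e.\ $x$; almost every $\xi$ has this property. Put $\Psi_s(x):=X_s(x,w(x)+\xi)$. Let $G\subset\T^3$ be the set of $x$ for which the initial point is regular and $J_t\le\frac1{100}$.

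\emph{Step 1: $\Psi_t$ is injective on $G$.} Take any lifts of two distinct points $x,x'\in G$, and let $Z_s=\Psi_s(x)-\Psi_s(x')$. The forcing cancels, so \eqref{eq:sym} gives
\[
|\eps\ddot Z+\dot Z|\le\alpha|Z|,\qquad\alpha_s:=a_s(\Psi_s(x))+a_s(\Psi_s(x')),\qquad\eps\int_0^t\alpha^2\le\frac1{25}.
\]
As long as $Z\ne0$, the ratio $y=|\dot Z|/|Z|$ satisfies $\eps\dot y\le-y+\eps y^2+\alpha$. Also $\eps y_0\le\eps\|\nabla w\|_{L^\infty}\le\frac1{10}$. By Lemma \ref{lem:riccati}, $|Z_s|\ge e^{-s/(4\eps)}|Z_0|$, so $Z$ cannot vanish on $[0,t]$.

\emph{Step 2: the Jacobian.} Let $x\in G$ and $D_s=\nabla\Psi_s(x)$. By Proposition \ref{prop:regular},
\[
\eps\ddot D+\dot D=\nabla u_s(\Psi_s(x))D,\qquad D_0=I,\quad\dot D_0=\nabla w(x).
\]
As long as $D$ is invertible, $S=\dot DD^{-1}$ solves $\eps(\dot S+S^2)+S=\nabla u_s(\Psi_s(x))$. Lemma \ref{lem:riccati} applies to $y=|S|$. In particular $S$ is bounded, so $D$ stays invertible on $[0,t]$. Since $\tr\nabla u_s=0$,
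\[
\log\det D_t=\int_0^t\tr S=-\eps\tr(S_t-S_0)-\eps\int_0^t\tr S^2\ge-3\Big(\frac14+\frac1{10}+\frac1{10}\Big)>-\log4 .
\]

\emph{Step 3: closing the loop.} The map $\Psi_t$ is differentiable at every point of $G$. Hence $G$ is a countable union of measurable sets on which $\Psi_t$ is Lipschitz, and the area formula applies \cite[3.1.8, 3.2.5]{Federer}. Steps 1 and 2 give $\int_G\varphi(\Psi_t)\dd x\le4\int\varphi$ for $\varphi\ge0$. We use $f_0(x,w(x)+\xi)\le g(\xi)$ and integrate in $\xi$ and $\gamma$:
\begin{equation}\label{eq:stopped}
\E\big[\varphi(X_t)\one_{J_t\le1/100}\big]\le4C_0\int\varphi .
\end{equation}
Let $\cG:=\{J_\infty\le\frac1{100}\}$. The first claim follows from \eqref{eq:stopped}. For the second, take $\varphi=a_t^2$:
\[
\frac{\PP(\cG^c)}{100}\le\eps\,\E\int_0^\infty a_t(X_t)^2\one_{J_t\le1/100}\dd t\le4C_0\eps\int_0^\infty\|a_t\|_{L^2}^2\dd t .\qedhere
\]
\end{proof}

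\begin{proof}[Proof of Theorem \ref{thm:density}]
The law of $X_t$ is $\rho_t$, so $\int(\rho_t-4C_0)_+\le\PP(\cG^c)$. Since $\cF\ge0$, \eqref{eq:free} gives $\int_0^\infty\|\nabla u\|_{L^2}^2\le C_0$.
\end{proof}

\begin{remark}[Existence of Leray solutions]\label{rem:existence}
We recall why the usual construction (cf.\ \cite{BDGM,CKL}) gives Definition \ref{def:leray} when $u_0\in L^2$ and $f_0$ is bounded with finite sixth moment. One mollifies the advecting velocity in both equations, and the force, with the same even kernel. This preserves \eqref{eq:free} and the bound $f_t\le e^{3t/\eps}\|f_0\|_{L^\infty}$. The moments $M_k=\iint|v|^kf$ satisfy
\[
\dot M_k\le C(\eps,T,f_0)\big(\|u\|_{L^{k+3}}M_k^{(k+2)/(k+3)}+M_{k-2}\big).
\]
For $k=3$ this closes by the energy bound. Then $F$ and the convective term are bounded in $L^1_TL^{3/2}$, and Duhamel's formula bounds $u$ in $L^1_TL^9$. So $k=6$ closes as well; see \cite{HMM} for such a bootstrap. As a result $F$ is bounded in $L^2_TL^2$, and iii) passes to the limit.
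\end{remark}

\section{The force exerted by fast particles}\label{sec:fast}

In this section $(u,f)$ is a Leray solution with data satisfying \eqref{H1}--\eqref{H2}, $T$ is fixed and $\eps$ is small. Let $(X,V)$ solve \eqref{eq:sde} with $\kappa=\eps$, and put $c_t:=V_t-u_t(X_t)$. Let $\mu=\mathrm dt\otimes\PP$ on $[0,T]\times\Omega$. We call an $\eps$-dependent set \emph{negligible} if its $\mu$-measure is $o(\eps)$. This is the relevant size because, by \eqref{eq:free} and the Cauchy--Schwarz inequality, any field $\Theta(t,x,v)$ satisfies
\begin{equation}\label{eq:CS}
\frac1\eps\int_0^T\!\!\iint|q||\Theta|\dd x\dd v\dd t\lesssim\Big(\frac1\eps\int|\Theta(t,X_t,V_t)|^2\dd\mu\Big)^{1/2}.
\end{equation}
We fix the parameters
\[
N:=\eps^{-1/10000},\qquad\Lambda:=N\eps^{-1/2},\qquad n:=N^{100},\qquad r:=N^2\eps,\qquad R:=n^2r .
\]

\subsection{Choice of a speed threshold}

\begin{lemma}\label{lem:threshold}
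We have
\begin{equation}\label{eq:tails}
\sup_{t}\E|V_t|^2\lesssim1,\qquad\int|c_t|^2\one_{|c_t|>N}\dd\mu\lesssim\eps .
\end{equation}
Moreover, there is $\lambda\in[N^{-2}\eps^{-1/2},N^{-1}\eps^{-1/2}]$ such that $\mu(|V_t|>\lambda)\lesssim\eps$ and the sets $\{\lambda<|V_t|\le8\lambda\}$ and $\{|V_t|>\Lambda\}$ are negligible.
\end{lemma}

\begin{proof}
Recall the entropy inequality $\int\varphi f\le\int f\log(f/f')+\log\int e^\varphi f'$ for probability densities $f,f'$. With $f'=M$ and $\varphi=|v|^2/4$ it gives the first bound. The Gaussian logarithmic Sobolev inequality \cite{Gross}, applied at each $(t,x)$, gives
\begin{equation}\label{eq:LSI}
\int_0^T\!\!\iint f\log\frac f{\rho M(v-u)}\le\frac12\int_0^T\!\!\iint\frac{|q|^2}f\lesssim\eps .
\end{equation}
Now take $f'=\rho M(v-u)$ and $\varphi=\frac14|v-u|^2\one_{|v-u|>N}$. Then $\log\iint e^\varphi f'\lesssim e^{-N^2/8}\lesssim\eps$, and the second bound follows.

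Let $\lambda_0=N^{-2}\eps^{-1/2}$. If $|V_t|>\lambda_0$, then $|c_t|>N$ or $|u_t(X_t)|>\lambda_0/2$. The energy bounds $u$ in $L^{10/3}([0,T]\times\T^3)$. So \eqref{eq:tails} and Theorem \ref{thm:density} yield
\[
\mu(|V_t|>\lambda_0)\lesssim\eps+\lambda_0^{-10/3}\lesssim\eps .
\]
The sets $\{8^k\lambda_0<|V_t|\le8^{k+1}\lambda_0\}$, $0\le k\le\log_8N$, are disjoint. One of them therefore has measure $\lesssim\eps/\log N$, and we take the corresponding $\lambda=8^k\lambda_0$. Finally, $\mu(|V_t|>\Lambda)\lesssim N^{-2}\eps$.
\end{proof}

\subsection{Fast particles travel in a few tubes}

Fast particles sit where $|u|>\lambda$, and this set has volume about $\eps^3$. The noise prevents them from following a set which is sparse at scales somewhat below $\eps$.

\begin{lemma}\label{lem:cubes}
There are sets $E_t\subset\T^3$, each a union of at most $N^{50}$ cubes of side at most $\eps$, such that $\{|V_t|>\lambda,\ X_t\notin E_t\}$ is negligible.
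\end{lemma}

\begin{proof}
Let $\tau=N^{-4}\eps$ and $\ell=N^{-6}\eps$. If $t<\tau$ or $\|u_t\|_{H^1}^2>N^5$, set $E_t=\emptyset$. These times have measure $\lesssim N^{-5}$, and $\PP(|V_t|>\lambda)\lesssim N^4\eps$ for every $t$. Their contribution is thus negligible, and we discard them.

Partition $\T^3$ into equal cubes with side in $[\ell/2,\ell]$. Let $E_t$ be the union of the cubes in which $\{|u_t|>\lambda\}$ fills a fraction at least $1/N$. By Sobolev's inequality, their number is
\[
\lesssim N\ell^{-3}\lambda^{-6}\|u_t\|_{L^6}^6\lesssim N\cdot N^{18}\cdot N^{12}\cdot N^{15}=N^{46}.
\]
The set $S_t:=\{|u_t|>\lambda\}\setminus E_t$ fills at most a fraction $1/N$ of every cube.

Let $\Omega_t:=\{\int_{t-\tau}^t|c_s|^2\dd s\le\eps\}$. Since $\tau N^2\le\eps/2$, Markov's inequality and \eqref{eq:tails} give
\[
\int_\tau^T\PP(\Omega_t^c)\dd t\le\frac{2\tau}\eps\int|c_s|^2\one_{|c_s|>N}\dd\mu\lesssim N^{-4}\eps .
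\]
On $\Omega_t$ we have $|V_t-V_{t-\tau}|\le1+\sqrt{2/\eps}\,|W_t-W_{t-\tau}|$. The last term exceeds $\lambda$ with probability $\lesssim\lambda^{-4}=o(\eps)$. The sets $\{|c_t|>N\}$ and $\{\lambda<|V_t|\le8\lambda\}$ are negligible too. So it suffices to show that
\begin{equation}\label{eq:toshow}
\{|V_{t-\tau}|>\lambda\}\cap\Omega_t\cap\{X_t\in S_t\}
\end{equation}
is negligible.

Condition on the past up to time $t-\tau$. On $[t-\tau,t]$, write $\mathrm dV=\sqrt{2/\eps}\,(\mathrm dW-b\dd s)$ with $b=c/\sqrt{2\eps}$. Let $\tilde b$ equal $b$ until $\int_{t-\tau}^s|b|^2$ reaches $\frac12$, and $0$ afterwards. Then $\tilde b=b$ a.e.\ on $\Omega_t$. By Girsanov's theorem, $\tilde W=W-\int\tilde b$ is a Brownian motion under a measure $\mathbb Q$ with $\E_{\mathbb Q}[(\mathrm d\PP/\mathrm d\mathbb Q)^2]\le e^{1/2}$. On $\Omega_t$,
\[
X_t=X_{t-\tau}+\tau V_{t-\tau}+\sqrt{2/\eps}\int_{t-\tau}^t(t-s)\dd\tilde W_s .
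\]
Under $\mathbb Q$ the right-hand side is Gaussian with covariance $\frac{2\tau^3}{3\eps}I=\frac23\ell^2I$. Its density $\mathsf p$ satisfies $\sum_Q|Q|\sup_Q\mathsf p\lesssim1$, where the sum is over the lifted cubes. So it lies in $S_t$ with $\mathbb Q$-probability $\lesssim1/N$. By the Cauchy--Schwarz inequality, the conditional $\PP$-probability of $\Omega_t\cap\{X_t\in S_t\}$ is $\lesssim N^{-1/2}$. Hence \eqref{eq:toshow} has measure $\lesssim N^{-1/2}\mu(|V_t|>\lambda)=o(\eps)$.
\end{proof}

Partition $[0,T]$ into intervals $I$ of equal length in $[\eps/2,\eps]$. The second half of the next proof is a simple instance of the crossing-time argument used for the Vlasov--Poisson system in \cite{Pfaff}.

\begin{lemma}\label{lem:tubes}
For each $I$ there are at most $n$ affine paths $Y^k:\bar I\to\T^3$, with speeds in $[4\lambda,2\Lambda]$, with the following property. If $d_t(x):=\min_k\dist(x,Y^k_t)$, where $\min\emptyset=\infty$, then both
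\[
\{|V_t|>\lambda,\ d_t(X_t)>r\}\qquad\text{and}\qquad\{|V_t|\le\lambda,\ d_t(X_t)\le2R\}
\]
are negligible.
\end{lemma}

\begin{proof}
\emph{Step 1: steady particles.} Call a particle \emph{steady} on $I$ if $\osc_IV\le3N$. We have
\[
\osc_IV\le N+\frac1{\eps N}\int_I|c_t|^2\one_{|c_t|>N}\dd t+\sqrt{2/\eps}\,\osc_IW .
\]
By Markov's inequality, \eqref{eq:tails} and Gaussian tail bounds, for some $c_0>0$,
\[
\sum_I|I|\,\PP(\text{not steady on }I)\lesssim N^{-2}\eps+e^{-c_0N^2}=o(\eps).
\]

\emph{Step 2: fast particles.} Let $p_t=\PP(|V_t|>\lambda,X_t\notin E_t)$. Choose $t_1$ in the first third and $t_2$ in the last third of $I$ with $|I|p_{t_i}\le3\int_Ip_t\dd t$. Call a particle \emph{typical} on $I$ if it is steady, $8\lambda\le|V_t|\le\Lambda$ for some $t\in I$, and $X_{t_i}\in E_{t_i}$ for $i=1,2$. A steady particle which reaches speed $8\lambda$ has speed larger than $\lambda$ on all of $I$. So by Step 1 and Lemmas \ref{lem:threshold} and \ref{lem:cubes}, outside a negligible set every particle with $|V_t|>\lambda$ is typical on the interval containing $t$.

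There are at most $n$ pairs formed by a cube of $E_{t_1}$ and a cube of $E_{t_2}$. For each pair visited at these times by a typical particle, pick one such particle $(X',V')$ and put $Y_t=X'_{t_1}+(t-t_1)V'_{t_1}$. Its speed lies in $[4\lambda,2\Lambda]$.

Let $X$ be any typical particle visiting the same pair. All displacements over $I$ are $\lesssim\Lambda\eps\ll1$, so for a suitable lift $X-Y=O(N\eps)$ at both $t_1$ and $t_2$. The derivative of $X-Y$ oscillates by at most $3N$, and $t_2-t_1\ge\eps/6$. Thus this derivative is $O(N)$, and $|X-Y|\le CN\eps\le r$ on $I$. This proves the first claim.

\emph{Step 3: slow particles.} A steady particle with $|V_t|\le\lambda$ for some $t\in I$ has speed at most $2\lambda$ on $I$. The component of $Y^k-X$ in the direction of $\dot Y^k$ then increases at rate at least $2\lambda$. So the particle spends a time at most $2R/\lambda$ within distance $2R$ of $Y^k$.

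If it ever comes that close, then at the left endpoint of $I$ it lies within distance $5\Lambda\eps$ of $Y^k$. By Theorem \ref{thm:density}, the probability that this happens for some $k$ is $\lesssim n(\Lambda\eps)^3+\eps\lesssim\eps$. Summing over the $O(1/\eps)$ intervals, steady particles contribute to the second set a measure
\[
\lesssim\frac1\eps\cdot\eps\cdot\frac{nR}\lambda\le N^{304}\eps^{3/2}=o(\eps).\qedhere
\]
\end{proof}

\subsection{Vanishing of the force}

We now cut off a stream function near the tubes. Cut-offs of this type are used in the study of small bodies in a viscous fluid, see e.g.\ \cite{HeIftimie}. Since our tubes may overlap, we use two scales, $r$ and $R$, to keep the test field bounded.

\begin{proposition}\label{prop:force}
For every $\psi\in C^\infty([0,T]\times\T^3;\R)$,
\[
\lim_{\eps\to0}\frac1\eps\int_0^T\!\!\iint\psi\,\one_{|v|>\lambda}\,q\dd x\dd v\dd t=0 .
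\]
\end{proposition}

\begin{proof}
By symmetry it suffices to treat the first component of $q$.

\emph{Step 1: the test field.} Fix a smooth $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On each $I$, define
\begin{align*}
\chi(t,x)&=1-\prod_k\big(1-\phi(\dist(x,Y^k_t)/R)\big),\\
\eta(t,x_2)&=1-\prod_k\big(1-\phi(\dist(x_2,Y^k_{t,2})/r)\big),
\end{align*}
where the subscript $2$ denotes the second coordinate. Let $\sigma(t,\cdot)$ be the periodic, mean-zero primitive of $\eta-\int_0^1\eta\dd x_2$. For $i=0,1,2$ and $i'=0,1$ we have
\begin{gather*}
|\nabla^i\chi|\lesssim(n/R)^i,\qquad|\partial_t\nabla^{i'}\chi|\lesssim\Lambda(n/R)^{i'+1},\qquad\int_0^1\eta\dd x_2\lesssim nr,\\
|\sigma|\lesssim nr,\quad|\partial_2\sigma|\le1,\quad|\partial_2^2\sigma|\lesssim n/r,\quad|\partial_t\sigma|\lesssim\Lambda n,\quad|\partial_t\partial_2\sigma|\lesssim\Lambda n/r .
\end{gather*}
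Set
\[
\theta:=\big(\partial_2(\psi\chi\sigma),\,-\partial_1(\psi\chi\sigma),\,0\big).
\]
This field is smooth on $\bar I\times\T^3$ and divergence free. It is supported in $\{d_t\le2R\}$, whose volume is $\lesssim nR^3=N^{706}\eps^3$. Since $R=n^2r$,
\begin{equation}\label{eq:theta}
|\theta|\lesssim1,\qquad|\nabla\theta|\lesssim n/r,\qquad|\partial_t\theta|\lesssim\Lambda n/r .
\end{equation}
On $\{d_t\le r\}$ we have $\chi=\eta=1$ and $\nabla\chi=0$, so there $\theta=\psi e_1+O(nr)$.

\emph{Step 2: the fluid equation.} From \eqref{eq:theta}, the size of the support and $N^{1000}=\eps^{-1/10}$ we get
\[
\|\theta_t\|_{L^2}\lesssim\eps^{7/5},\qquad\|\nabla\theta_t\|_{L^2}+\|\nabla\theta_t\|_{L^{3/2}}+\|\partial_t\theta_t\|_{L^{6/5}}\lesssim\eps^{2/5}.
\]
Test the fluid equation with $\theta$ on $I$:
\[
\int_I\langle F,\theta\rangle\dd t=\big[\langle u,\theta\rangle\big]_{\partial I}+\int_I\big(\langle\nabla u-u\otimes u,\nabla\theta\rangle-\langle u,\partial_t\theta\rangle\big)\dd t .
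\]
In absolute value, the right-hand side is $\lesssim\eps^{7/5}+\eps^{2/5}\int_I(1+\|u\|_{H^1}^2)\dd t$. Summing over $I$,
\begin{equation}\label{eq:tested}
\frac1\eps\int_0^T\!\!\iint q\cdot\theta\dd x\dd v\dd t=\int_0^T\langle F,\theta\rangle\dd t=O(\eps^{2/5}).
\end{equation}

\emph{Step 3: conclusion.} The field $\Theta=\theta-\psi e_1\one_{|v|>\lambda}$ is bounded. Outside the two negligible sets of Lemma \ref{lem:tubes}, $\Theta(t,X_t,V_t)$ vanishes if $|V_t|\le\lambda$ and is $O(nr)$ otherwise. Since $\mu(|V_t|>\lambda)\lesssim\eps$ and $nr\to0$, we get $\int|\Theta|^2\dd\mu=o(\eps)$. The claim follows from \eqref{eq:CS} and \eqref{eq:tested}.
\end{proof}

\section{Applications to hydrodynamic limits}\label{sec:limits}

\subsection{Proof of the main result}

We restore the superscript $\eps$ and set
\[
U^\eps:=\{(t,x):\rho^\eps_t(x)\le8C_0\},\qquad\bar\rho^\eps:=\rho^\eps\one_{U^\eps},\qquad\Sigma^\eps:=\int v\otimes vf^\eps\dd v .
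\]
By Theorem \ref{thm:density},
\begin{equation}\label{eq:bar}
\sup_t\|\rho^\eps_t-\bar\rho^\eps_t\|_{L^1}\lesssim\eps .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By a diagonal argument we may fix $T$. We extract subsequences without relabelling.

\emph{Step 1: compactness.} On $U^\eps$ we have $|j^\eps-\rho^\eps u^\eps|^2=|\int q^\eps\dd v|^2\le8C_0\int|q^\eps|^2/f^\eps\dd v$. Outside $U^\eps$ we use $|j^\eps|^2\le\rho^\eps\int|v|^2f^\eps\dd v$ and \eqref{eq:bar}. This gives
\begin{equation}\label{eq:j}
\|\one_{U^\eps}(j^\eps-\rho^\eps u^\eps)\|_{L^2_TL^2}+\|j^\eps-\bar\rho^\eps u^\eps\|_{L^2_TL^1}\lesssim\eps^{1/2}.
\end{equation}
The conservation laws
\[
\partial_t\rho^\eps=-\nabla\cdot j^\eps,\qquad\partial_t\Pi(u^\eps+j^\eps)=\Pi\big(\Delta u^\eps-\nabla\cdot(u^\eps\otimes u^\eps+\Sigma^\eps)\big)
\]
have right-hand sides bounded in $L^\infty_TH^{-3}$, by \eqref{eq:tails} and the embedding $L^1\subset H^{-2}$. Moreover $\rho^\eps$ and $\Pi(u^\eps+j^\eps)$ are bounded in $L^\infty_TH^{-2}$. By the Arzel\`a--Ascoli theorem, both converge in $C([0,T];H^{-3})$. Let $\rho$ be the limit of $\rho^\eps$, so that $\rho\le4C_0$, and let $u$ be the weak limit of $u^\eps$ in $L^2_TH^1$.

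The functions $\bar\rho^\eps$ and $\Pi((1+\bar\rho^\eps)u^\eps)$ are bounded in $L^\infty_TL^2$. By \eqref{eq:bar}, \eqref{eq:j} and interpolation, they converge strongly in $L^2_TH^{-1}$. We now argue as in \cite[Ch.~2]{Lions}. The first convergence gives $\bar\rho^\eps u^\eps\rightharpoonup\rho u$ in $L^2_TL^2$. The second, paired with $u^\eps$, gives
\[
\int_0^T\!\!\int(1+\bar\rho^\eps)|u^\eps|^2\to\int_0^T\!\!\int(1+\rho)|u|^2 .
\]
Expanding the square, we find $\int_0^T\!\int(1+\bar\rho^\eps)|u^\eps-u|^2\to0$. So $u^\eps\to u$ in $L^2_TL^2$. By \eqref{eq:j}, $\rho$ solves the continuity equation with datum $\rho_0$.

By \eqref{eq:LSI} and Pinsker's inequality, $f^\eps-\rho^\eps M(v-u^\eps)\to0$ in $L^1$. Hence $f^\eps-\bar\rho^\eps M(v-u)\to0$ in $L^1$, and the stated convergence of $f^\eps$ follows.

\emph{Step 2: the truncated momentum.} Let $\lambda$ be as in Lemma \ref{lem:threshold} and $\phi$ as in the proof of Proposition \ref{prop:force}. Put
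\[
\beta(v)=v\,\phi(|v|/\lambda),\qquad j^\eps_\lambda=\int\beta f^\eps\dd v,\qquad\Sigma^\eps_\lambda=\int\beta\otimes vf^\eps\dd v .
\]
Multiply the kinetic equation by $\beta$, integrate in $v$ and add the fluid equation:
\begin{equation}\label{eq:trunc}
\partial_t(u^\eps+j_\lambda^\eps)+\nabla\cdot(u^\eps\otimes u^\eps+\Sigma^\eps_\lambda)-\Delta u^\eps+\nabla p^\eps=\frac1\eps\int(I-\nabla\beta)q^\eps\dd v .
\end{equation}
The matrix $I-\nabla\beta-\one_{|v|>\lambda}I$ is bounded and vanishes unless $\lambda<|v|\le2\lambda$. By \eqref{eq:CS}, Lemma \ref{lem:threshold} and Proposition \ref{prop:force}, the right-hand side of \eqref{eq:trunc} tends to zero against every smooth field on $[0,T]\times\T^3$. Also $\|j^\eps_\lambda-j^\eps\|_{L^1}\lesssim1/\lambda$ at every time, including $t=0$.

\emph{Step 3: the truncated stress.} We claim that
\begin{equation}\label{eq:stress}
\Sigma^\eps_\lambda-\bar\rho^\eps(I+u^\eps\otimes u^\eps)\to0\quad\text{in }L^1_TL^1 .
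\end{equation}
Outside $U^\eps$, the norm of $\Sigma_\lambda^\eps$ is $\lesssim\lambda^2\eps\le N^{-2}$ by \eqref{eq:bar}. On $U^\eps$ we use
\[
|v|^2\one_{|v|>\lambda}\le4|v-u^\eps|^2\one_{|v-u^\eps|>N}+4|u^\eps|^2\one_{|u^\eps|>\lambda/2}.
\]
Together with \eqref{eq:tails} and the $L^{10/3}$ bound on $u^\eps$, this gives $\one_{U^\eps}(\Sigma^\eps_\lambda-\Sigma^\eps)\to0$ in $L^1_TL^1$. Finally, integration by parts in $v$ yields
\[
\Sigma^\eps=\rho^\eps I+u^\eps\otimes j^\eps+\int q^\eps\otimes v\dd v .
\]
The last term is $O(\eps^{1/2})$ in $L^1_TL^1$, by \eqref{eq:free} and \eqref{eq:tails}. On $U^\eps$ we may replace $j^\eps$ by $\rho^\eps u^\eps$, by \eqref{eq:j}. This proves \eqref{eq:stress}.

We can now pass to the limit in \eqref{eq:trunc}, tested with a smooth divergence-free field vanishing at $t=T$. The term $\rho I$ drops out, and we obtain the momentum equation of \eqref{INS} with datum $m_0$.

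\emph{Step 4: the energy inequality.} At given mass and momentum the entropy is minimized by a Maxwellian, so
\[
\cF(u^\eps,f^\eps)\ge\frac12\int\Big(|u^\eps|^2+\frac{|j^\eps|^2}{\rho^\eps}\Big)+\int\rho^\eps\log\rho^\eps .
\]
The right-hand side is convex and weakly lower semicontinuous. Average \eqref{eq:free} over an arbitrary time interval and let $\eps\to0$. For well-prepared data we obtain, for a.e.\ $t$,
\[
\frac12\int(1+\rho_t)|u_t|^2+\int\rho_t\log\rho_t+\int_0^t\|\nabla u\|_{L^2}^2\le\frac12\int(1+\rho_0)|u_0|^2+\int\rho_0\log\rho_0 .
\]
Bounded solutions of the continuity equation with a divergence-free drift in $L^2_TH^1$ are renormalized \cite{DL}. So the two entropies are equal, and \eqref{eq:limitenergy} follows.
\end{proof}

\subsection{Consequences}

Proposition \ref{prop:good} lets us apply the logarithmic estimate of Crippa and De Lellis \cite{CDL} to inertial particles. For a divergence-free $u\in L^2_TH^1$ and $\kappa\ge0$, let $\Phi$ be the regular Lagrangian flow of $\mathrm dY=u_t(Y)\dd t+\sqrt{2\kappa}\dd W$. It is constructed for each realization of $W$, as in \cite[Sec.~2.1]{Galeati}, and it preserves Lebesgue measure.

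\begin{proposition}\label{prop:paths}
Let $u^\eps$ satisfy \eqref{eq:class} with $\int_0^\infty\|\nabla u^\eps\|_{L^2}^2\le C_0$, and let $u^\eps\to u$ in $L^2_TL^2$. Let $(X^\eps,V^\eps)$ solve \eqref{eq:sde} with field $u^\eps$, diffusivity $\kappa_\eps\to\kappa$ and initial density satisfying \eqref{H2}. If $\eps^2\sup_{t\le T}\E|V_t^\eps|^2\to0$, then
\[
\sup_{t\le T}\E\big[1\wedge|X^\eps_t-\Phi_t(X_0^\eps)|\big]\to0 .
\]
In particular, this holds with $\kappa=0$ in the setting of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
Let $Y_t=\Phi_t(X_0)$, whose law has density at most $C_0$. Put
\[
e_t=\eps(V_t-V_0)+(\sqrt{2\kappa}-\sqrt{2\kappa_\eps})W_t,\qquad Z=X+e-Y .
\]
Then $Z_0=0$ and $\dot Z=u^\eps(X)-u(Y)$. Set $\delta=\eps+\|u^\eps-u\|_{L^2_TL^2}+\sup_{t\le T}(\E|e_t|^2)^{1/2}$, which tends to $0$. By \eqref{eq:sym} for $u^\eps$,
\[
\frac{\mathrm d}{\mathrm dt}\log\Big(1+\frac{|Z|}\delta\Big)\le\frac{|u^\eps-u|(Y)}\delta+\big(a^\eps(X)+a^\eps(Y)\big)\Big(1+\frac{|e|}\delta\Big).
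\]
Proposition \ref{prop:good} and the Cauchy--Schwarz inequality give $\E[\one_\cG\sup_{t\le T}\log(1+|Z_t|/\delta)]\lesssim1$. Since $\PP(\cG^c)\to0$, it follows that $\sup_{t\le T}|Z_t|\to0$ in probability. As $\E|e_t|\le\delta$, the claim follows.
\end{proof}

We close with the \emph{light-particle regimes} of \cite{GJV1,HKM}. Written in the physical velocity variable, they couple \eqref{eq:FP}, for a fixed $\kappa\ge0$, with
\begin{equation}\label{eq:light}
\partial_tu+(u\cdot\nabla)u-\Delta u+\nabla p=F:=\int q\dd v,\qquad\nabla\cdot u=0,
\end{equation}
where now $q:=(v-u)f+\frac\kappa\eps\nabla_vf$. For data of bounded free energy (energy, if $\kappa=0$), the natural a priori bound is
\begin{equation}\label{eq:lightbound}
\sup_t\Big(\|u_t\|_{L^2}^2+\eps\iint|v|^2f_t\Big)+\int_0^\infty\Big(\|\nabla u\|_{L^2}^2+\iint\frac{|q|^2}f\Big)\dd t\le C_0 .
\end{equation}

\begin{theorem}\label{thm:light}
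Let $(u^\eps,f^\eps)$ be weakly continuous solutions of \eqref{eq:FP} and \eqref{eq:light} satisfying \eqref{H2}, \eqref{eq:lightbound} and i), iii) of Definition \ref{def:leray}. Let $u_0^\eps\rightharpoonup u_0$ and $\rho^\eps_0\rightharpoonup\rho_0$. Then, along a subsequence, $u^\eps\to u$ in $L^2_\loc L^2$ and $\rho^\eps_t\rightharpoonup\rho_t$ for every $t$. Here $u$ is a global weak solution of the unforced Navier--Stokes equations with datum $u_0$, and $\rho$ is the bounded solution of $\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho$ with datum $\rho_0$.
\end{theorem}

\begin{proof}
Lemma \ref{lem:FGT} and Proposition \ref{prop:good} apply without change, so \eqref{eq:bar} holds. The force is bounded in $L^2_TL^1$, so $u^\eps$ is compact in $L^2_TL^2$ by the Aubin--Lions lemma. The statement on $\rho$ then follows from Proposition \ref{prop:paths}. It remains to show that $F^\eps\to0$ against divergence-free fields.

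Define $\beta$, $j^\eps_\lambda$ and $\Sigma_\lambda^\eps$ as before, now with $\lambda=\eps^{-3/4}$. Since $\PP(|V_t|>\lambda)\lesssim\eps^{1/2}$,
\[
\eps\partial_tj^\eps_\lambda+\eps\nabla\cdot\Sigma^\eps_\lambda=-\int\nabla\beta\,q^\eps\dd v=-F^\eps+o(1)\quad\text{in }L^1_TL^1 .
\]
We have $\eps\|j_\lambda^\eps\|_{L^1}\lesssim\eps\lambda\to0$. Outside $U^\eps$, the $L^1$ norm of $\eps\Sigma^\eps_\lambda$ is $\lesssim\eps^2\lambda^2\to0$. On $U^\eps$,
\[
\eps\Sigma^\eps_\lambda=\eps\int\beta\otimes q^\eps\dd v+\eps j_\lambda^\eps\otimes u^\eps+\kappa\int\nabla\beta\,f^\eps\dd v .
\]
The first two terms are $O(\eps\lambda)$ in $L^1_TL^1$, and the third is $\kappa\rho^\eps I+o(1)$. So $F^\eps$ is asymptotically a gradient.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:main} shows that fast particles exert no force in the limit. It does not show that they carry no energy, and we do not know whether $\iint_{|v|>\lambda}|v|^2f^\eps$ tends to zero in $L^1(0,T)$. The noise is needed only in Lemma \ref{lem:cubes}. Without it, we cannot rule out that fast particles gather on extremely thin filaments.
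\end{remark}

\begin{thebibliography}{99}
\bibitem{BDGM} L. Boudin, L. Desvillettes, C. Grandmont, A. Moussa, \emph{Global existence of solutions for the coupled Vlasov and Navier--Stokes equations}, Differential Integral Equations 22 (2009).
\bibitem{BCDL} E. Bru\`e, M. Colombo, C. De Lellis, \emph{Positive solutions of transport equations and classical nonuniqueness of characteristic curves}, Arch. Ration. Mech. Anal. 240 (2021).
\bibitem{CarCri} L. Caravenna, G. Crippa, \emph{A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation}, Comm. Partial Differential Equations 46 (2021).
\bibitem{CKL} M. Chae, K. Kang, J. Lee, \emph{Global existence of weak and classical solutions for the Navier--Stokes--Vlasov--Fokker--Planck equations}, J. Differential Equations 251 (2011).
\bibitem{CDL} G. Crippa, C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008).
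\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{FFS} G. Falkovich, A. Fouxon, M. G. Stepanov, \emph{Acceleration of rain initiation by cloud turbulence}, Nature 419 (2002).
\bibitem{Federer} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{FGT} C. Foias, C. Guillop\'e, R. Temam, \emph{New a priori estimates for Navier--Stokes equations in dimension 3}, Comm. Partial Differential Equations 6 (1981).
\bibitem{Galeati} L. Galeati, \emph{Almost-everywhere uniqueness of Lagrangian trajectories for 3D Navier--Stokes revisited}, arXiv preprint, 2024.
\bibitem{GSR} F. Golse, L. Saint-Raymond, \emph{The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels}, Invent. Math. 155 (2004).
\bibitem{GJV1} T. Goudon, P.-E. Jabin, A. Vasseur, \emph{Hydrodynamic limit for the Vlasov--Navier--Stokes equations. I. Light particles regime}, Indiana Univ. Math. J. 53 (2004).
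\bibitem{GJV2} T. Goudon, P.-E. Jabin, A. Vasseur, \emph{Hydrodynamic limit for the Vlasov--Navier--Stokes equations. II. Fine particles regime}, Indiana Univ. Math. J. 53 (2004).
\bibitem{Gross} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975).
\bibitem{HKM} D. Han-Kwan, D. Michel, \emph{On hydrodynamic limits of the Vlasov--Navier--Stokes system}, Mem. Amer. Math. Soc. 302 (2024).
\bibitem{HMM} D. Han-Kwan, A. Moussa, I. Moyano, \emph{Large time behavior of the Vlasov--Navier--Stokes system on the torus}, Arch. Ration. Mech. Anal. 236 (2020).
\bibitem{HeIftimie} J. He, D. Iftimie, \emph{On the small rigid body limit in 3D incompressible flows}, J. Lond. Math. Soc. 104 (2021).
\bibitem{Hofer} R. M. H\"ofer, \emph{The inertialess limit of particle sedimentation modeled by the Vlasov--Stokes equations}, SIAM J. Math. Anal. 50 (2018).
\bibitem{LBL} C. Le Bris, P.-L. Lions, \emph{Existence and uniqueness of solutions to Fokker--Planck type equations with irregular coefficients}, Comm. Partial Differential Equations 33 (2008).
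\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1}, Oxford University Press, 1996.
\bibitem{Maxey} M. R. Maxey, \emph{The gravitational settling of aerosol particles in homogeneous turbulence and random flow fields}, J. Fluid Mech. 174 (1987).
\bibitem{MV} A. Mellet, A. Vasseur, \emph{Asymptotic analysis for a Vlasov--Fokker--Planck/compressible Navier--Stokes system of equations}, Comm. Math. Phys. 281 (2008).
\bibitem{Pfaff} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992).
\bibitem{RRS} J. C. Robinson, J. L. Rodrigo, W. Sadowski, \emph{The Three-Dimensional Navier--Stokes Equations}, Cambridge University Press, 2016.
\bibitem{SuYao} Y. Su, L. Yao, \emph{Hydrodynamic limit for the inhomogeneous incompressible Navier--Stokes/Vlasov--Fokker--Planck equations}, J. Differential Equations 269 (2020).
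\end{thebibliography}

\end{document}
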